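\documentclass[11pt, letterpaper]{amsart}
\usepackage[left=1.3in, right=1.3in, top=1in, bottom=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem{MAINTHM}{Theorem}
\renewcommand{\theMAINTHM}{\Alph{MAINTHM}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

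\title{Connectivity of the Masur Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Masur domain of a handlebody is an open dense set of projective measured laminations on which the handlebody group acts properly discontinuously. We show that it is connected in every genus $g\ge 2$, as is any finite intersection of Masur domains of compression bodies. We deduce this from a local statement: the limit set of a handlebody separates no connected open subset of the space of ending laminations.
\end{abstract}

\maketitle

\section*{Introduction}

Let $V$ be a handlebody whose boundary $S$ has genus $g\ge2$. The mapping classes of $S$ that extend over $V$ act on Thurston's sphere $\PML(S)$ much as a Kleinian group acts on the Riemann sphere. The \textbf{limit set} $\Lambda(V)$ of this action is the closure of the set of curves that bound disks in $V$, and the \textbf{Masur domain} is
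\[
\cO(V):=\{\lambda\in\PML(S)\ |\ i(\lambda,\mu)>0\text{ for all }\mu\in\Lambda(V)\}.
\]
Masur \cite{Masur} proved that the limit set is connected and has empty interior, and that the action on $\cO(V)$ is properly discontinuous. Kerckhoff \cite{Kerckhoff} showed that the limit set has measure zero (see also \cite{Gadre}). Otal \cite{Otal} extended the definition to compression bodies, and the Masur domain has since been a basic tool for hyperbolic 3-manifolds with compressible boundary. It contains their ending laminations \cite{Canary}, and it governs algebraic convergence \cite{KS}.

In this paper, we determine the number of components of this domain of discontinuity. The closest earlier result is due to Lecuire \cite{Lecuire}, who introduced the set of \emph{doubly incompressible} laminations and proved that it is open and path connected. His set contains the Masur domain, but is in general larger. To our knowledge, it was not known in any genus $g\ge2$ whether the Masur domain itself is connected.

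\begin{MAINTHM}\label{thm:A}
The Masur domain of a handlebody of genus $g\ge2$ is connected. More generally, if $C_1,\ldots,C_k$ are compression bodies with the same exterior boundary $S$ of genus $g\ge 2$, then $\cO(C_1)\cap\cdots\cap\cO(C_k)$ is connected.
\end{MAINTHM}

For example, the laminations that lie in the Masur domains of both sides of a Heegaard splitting form a connected set. Theorem~\ref{thm:A} cannot be proved by general position. The laminations that do not cross the boundary of a given essential disk form a ball of codimension one in the complement of $\cO(V)$, so this complement does separate $\PML(S)$ locally.

One can ask the same question in the space $\EL(S)$ of ending laminations. This space was shown to be connected in most cases by Leininger--Schleimer \cite{LS}, and to be connected and locally path connected by Gabai \cite{Gabai09}. Whether a measure on an ending lamination lies in $\cO(V)$ depends only on its support, so the Masur domain determines an open set $\EL_V\subset\EL(S)$. Here even local separation does not occur.

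\begin{MAINTHM}\label{thm:B}
Let $S$ be a closed orientable surface of genus $g\ge2$, and let $\mathcal V$ be any collection of handlebodies with boundary $S$. For every connected open set $W\subset\EL(S)$, the set
\[
W\cap\bigcap_{V\in\mathcal V}\EL_V
\]
is path connected and dense in $W$.
\end{MAINTHM}

In particular, $\EL_V$ is path connected, and so is the set of ending laminations that lie in the Masur domain of every handlebody. By Klarreich \cite{Klarreich}, $\EL(S)$ is the Gromov boundary of the curve graph $\cC(S)$. This lets us show that the set $\cD(V)\subset\cC(S)$ of curves bounding disks does not coarsely separate the curve graph.

\begin{MAINTHM}\label{thm:C}
Let $V$ be a handlebody of genus $g\ge 2$. For every $r$ there is $R$ such that any two curves at distance at least $R$ from $\cD(V)$ are joined by a path in $\cC(S)$ that avoids the $r$-neighborhood of $\cD(V)$.
\end{MAINTHM}

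When $g=1$, the Masur domain is a circle minus a point. The Masur domains of two different solid tori then have disconnected intersection, so the genus assumption is needed. For $g\ge2$, Gabai \cite{Gabai14} showed that $\EL(S)$ is $(3g-5)$-connected. We do not know if the same is true of $\cO(V)$ or $\EL_V$.

Our argument uses \emph{tight} laminations, those that contain all three seams in every pair of pants of some pants decomposition by disk boundaries. Conditions of this kind go back to Whitehead \cite{Whitehead}. They appear in the work of Masur and Otal, and in the study of Heegaard splittings \cite{Kobayashi,Hempel,LM}. We first join nearby points of the Masur domain by paths of tight measured laminations. Such paths may leave $\cO(V)$, so we then apply Gabai's theorem \cite{Gabai09} on approximating a generic path of measured laminations by a path of ending laminations. There are two difficulties. The first path must stay close to a given ending lamination, which we achieve by twisting heavily along long disk boundaries. Also, Gabai's approximation forgets closed leaves, and a closed leaf may be exactly what makes a lamination tight. We show that this does not happen along a generic path.

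Section~\ref{sec:prelim} collects background on laminations and states Gabai's approximation theorem. In Section~\ref{sec:tight}, we compare tight laminations with the Masur domain. Sections~\ref{sec:near} and~\ref{sec:leaf} deal with the two difficulties above, and Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Laminations}
Fix a closed oriented hyperbolic surface $S$ of genus $g\ge2$. A \textbf{curve} is a simple closed geodesic, and a \textbf{lamination} is a nonempty geodesic lamination. Laminations form a compact space in the Hausdorff topology, and this topology is the same whether we view them in $S$ or in the projective tangent bundle $PT(S)$. By a \textbf{Hausdorff limit} of a sequence we mean the limit of a subsequence. We refer to \cite{FLP,PH} for background.

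Write $\ML$ for the space of measured laminations on $S$. We denote the support of $\lambda\in\ML$ by $|\lambda|$, its length by $\ell(\lambda)$, and the intersection number by $i(\cdot,\cdot)$. We identify $\PML$ with the set of measured laminations of length $1$, and we use the same symbol for a scale-invariant subset of $\ML\setminus\{0\}$ and for its image in $\PML$.

An \textbf{ending lamination} is a minimal lamination that crosses every curve. We call $\lambda\in\ML$ \textbf{filling} if $|\lambda|$ is an ending lamination. Filling laminations are dense in $\PML$, and so are the uniquely ergodic filling ones. The set $\EL$ of ending laminations has the quotient topology from the filling part of $\PML$. For $\xi\in\EL$, let $\Delta(\xi)\subset\PML$ be the simplex of measures on $\xi$. We will use the following facts.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} If $\lambda_k\to\lambda$ in $\ML\setminus\{0\}$, then every Hausdorff limit of $|\lambda_k|$ contains $|\lambda|$ \cite[Proposition 3.2]{Gabai09}.
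\item\label{L2} Let $\xi\in\EL$. If $\mu\in\Delta(\xi)$, $\lambda\in\PML$ and $i(\lambda,\mu)=0$, then $\lambda\in\Delta(\xi)$. A lamination containing $\xi$ is obtained by adding diagonals of complementary polygons, so each of its sublaminations contains $\xi$.
\item\label{L3} The map $\lambda\mapsto|\lambda|$ from the filling part of $\PML$ to $\EL$ is closed, and its fibers $\Delta(\xi)$ are compact and connected. A sequence converges to $\xi$ in $\EL$ if and only if all of its Hausdorff limits contain $\xi$. See \cite[Section 1]{Gabai14} and \cite{Hamenstadt}.
\item\label{L4} The space $\EL$ is connected and locally path connected \cite[Theorem 0.1]{Gabai09}. It is completely metrizable \cite[Section 1]{Gabai14}.
\end{enumerate}

\subsection{Handlebodies and the Masur domain}
Fix a handlebody $V$ with $\partial V=S$, and write $\Lambda=\Lambda(V)$ and $\cO=\cO(V)$. A \textbf{meridian} is a curve that bounds a disk in $V$. By Dehn's lemma, this is the same as a curve that is trivial in $\pi_1V$. A \textbf{cut system} is a union $\Sigma$ of $g$ disjoint meridians with connected complement. Every curve that does not cross a cut system is a meridian. Two cut systems are \textbf{compatible} if they do not cross.

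The set $\cO$ is open because $\Lambda$ is compact. It is dense because $\Lambda$ has empty interior \cite{Masur} and every uniquely ergodic filling lamination outside $\Lambda$ lies in $\cO$. By \ref{L2}, each simplex $\Delta(\xi)$ is either contained in $\cO$ or disjoint from it, and
\[
\EL_V:=\{\xi\in\EL\ |\ \Delta(\xi)\subset\cO\}=\{\xi\in\EL\ |\ \Delta(\xi)\cap\Lambda=\emptyset\}.
\]
It follows that $\EL_V$ is open and dense in $\EL$.

\subsection{Almost filling paths}
For a curve $c$, let $\ML(S\setminus c)$ be the set of measured laminations whose support is disjoint from $c$, and put
\[
B_c:=\{\lambda\in\ML\ |\ i(\lambda,c)=0\}=\{\nu+tc\ |\ \nu\in\ML(S\setminus c),\ t\ge0\}.
\]
In the piecewise linear structure of $\ML$, the set $B_c\cong\ML(S\setminus c)\times[0,\infty)$ is a polyhedron of codimension one, and $B_c\cap B_{c'}$ is a polyhedron of codimension at least two when $c\ne c'$ \cite[Proposition 2.2]{Gabai09}.

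Following Gabai, a \textbf{PL almost filling path} is a piecewise linear path $h:[0,1]\to\ML$ that has filling endpoints and vertices, is transverse to each $B_c$, and misses each $B_c\cap B_{c'}$. Let $h(s)^*$ be the lamination obtained from $|h(s)|$ by deleting its closed leaf, if there is one. Then either $h(s)^*$ is an ending lamination, or there is a curve $c$ such that $h(s)^*$ consists of one minimal lamination filling each component of $S\setminus c$.

\begin{theorem}[{Gabai \cite[Proposition 3.2 and Lemma 5.1]{Gabai09}; see also \cite[Section 4]{HP}}]\label{thm:gabai}
Let $h$ be a PL almost filling path.
\begin{enumerate}[label=(\roman*)]
\item If $s_k\to s$, then every Hausdorff limit of $h(s_k)^*$ contains $h(s)^*$.
\item For every $\eps>0$ there is a path in $\EL$ from $|h(0)|$ to $|h(1)|$ with the following property. For each point $\eta$ on it, there are $s\in[0,1]$ and a lamination $\widetilde\eta\supset\eta$ such that $h(s)^*$ lies in the $\eps$-neighborhood of $\widetilde\eta$ in $PT(S)$.
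\end{enumerate}
\end{theorem}

We will apply this in the following form.

\begin{corollary}\label{cor:gabai}
Let $h$ be a PL almost filling path. Let $\cU$ be a set of laminations, open in the Hausdorff topology, such that every lamination containing some $h(s)^*$ belongs to $\cU$. Then $|h(0)|$ and $|h(1)|$ are joined by a path in $\EL$ all of whose points belong to $\cU$.
\end{corollary}

\begin{proof}
Suppose not. For $\eps=1/k$, the path in Theorem~\ref{thm:gabai}(ii) contains a point $\eta_k\notin\cU$, with associated $s_k$ and $\widetilde\eta_k$. Pass to a subsequence so that $s_k\to s$, and so that $\eta_k\to L$ and $\widetilde\eta_k\to\widetilde L$ in the Hausdorff topology. Then $L\notin\cU$, and by Theorem~\ref{thm:gabai}(i) the lamination $\widetilde L$ contains both $L$ and $h(s)^*$. We reach a contradiction by showing that $L\supset h(s)^*$.

If $h(s)^*$ is an ending lamination, this is \ref{L2}. Otherwise, let $\nu$ be a minimal component of $h(s)^*$, filling a component $Y$ of $S\setminus c$. Each $\eta_k$ meets a fixed curve in the interior of $Y$, so some leaf of $L$ meets the interior of $Y$. This leaf does not cross $\nu$. Hence it belongs to $\nu$, or it enters a complementary region of $\nu$ in $Y$. Such a region is an ideal polygon or a crown around $c$. A geodesic in a crown cannot approach $c$ at both ends, by convexity of the distance to $c$. So in both kinds of regions, one end of the leaf runs out a spike. As $\nu$ is minimal, the closure of the leaf contains $\nu$.
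\end{proof}

\section{Tight Laminations}\label{sec:tight}

In this section, we define the set $\cT$ of tight measured laminations. We show that it contains $\cO$ and has the same filling elements. These facts are variants of classical results \cite{Whitehead,Masur,Otal}. We include proofs because we need the precise form of the surgery in Lemma~\ref{lem:surgery}.

\subsection{Seams and waves}
Let $P$ be a pants decomposition of $S$ by meridians. We regard each pair of pants as having three distinct boundary circles, even if two are identified in $S$. A geodesic arc properly embedded in a pair of pants is a \textbf{seam} if it joins two different boundary circles, and a \textbf{wave} otherwise.

\begin{definition}
A lamination is \textbf{$P$-tight} if, in every pair of pants of $P$, its leaves contain a seam between each two boundary circles. It is \textbf{tight} if it is $P$-tight for some pants decomposition $P$ by meridians. We write $U_P\subset\ML$ for the set of measured laminations with $P$-tight support, and $\cT:=\bigcup_PU_P$.
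\end{definition}

The disks bounded by $P$ lift to the universal cover of $V$. Let $T_P$ be the simplicial tree dual to these lifts, with its action of $\pi_1V$.

\begin{lemma}\label{lem:tight}
\begin{enumerate}[label=(\roman*)]
\item Being $P$-tight is an open condition in the Hausdorff topology, and it passes to larger laminations. The sets $U_P$ and $\cT$ are open.
\item If $\gamma$ is a closed leaf of a $P$-tight lamination, then $i(\gamma,P)>0$, and $i(\gamma,P)$ is the translation length of $\gamma$ on $T_P$. In particular, $\gamma$ is not a meridian.
\item $\cT\cap\Lambda=\emptyset$. Every tight ending lamination lies in $\EL_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
A seam is a compact segment that crosses $P$ transversely at its two ends, so it persists in nearby laminations. Together with \ref{L1}, this gives (i).

A $P$-tight lamination crosses every curve of $P$, so $\gamma$ is not a curve of $P$, and $i(\gamma,P)>0$. A wave at one boundary circle separates the other two, and thus crosses every seam between them. Hence $\gamma$ contains no wave. This says that a lift of $\gamma$ traces a path without backtracking in $T_P$, which gives (ii).

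By (ii), the open set $\cT$ contains no meridian, so it misses $\Lambda$. If $\xi\in\EL$ is tight, then $\Delta(\xi)\subset\cT$ misses $\Lambda$. This gives (iii).
\end{proof}

\subsection{Tightening by surgery}

\begin{lemma}[Surgery Lemma]\label{lem:surgery}
Let $\lambda\in\ML$ have positive intersection number with every meridian, and let $\Sigma$ be a cut system. Then at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item There is a cut system $\Sigma'$ compatible with $\Sigma$ such that $i(\lambda,\Sigma')<i(\lambda,\Sigma)$.
\item $\lambda\in U_P$ for some pants decomposition $P\supset\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $S$ along $\Sigma$ to get a sphere $Q$ with $2g$ holes. A minimal component of $|\lambda|$ that does not cross $\Sigma$ would be a meridian or would fill a subsurface bounded by meridians. In either case some meridian would have zero intersection with $\lambda$. So $|\lambda|\cap Q$ is a union of compact essential arcs, in finitely many parallelism classes. Let $\Gamma$ be the planar graph with a vertex for each boundary circle of $Q$ and an edge for each class. It is connected, as otherwise a meridian in $Q$ would be disjoint from $|\lambda|$.

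\textbf{Case 1. $\Gamma$ has a loop or a cut vertex.} Then there is an essential arc $\alpha\subset Q$, disjoint from $|\lambda|$, with both ends on one boundary circle $v$. Joining $\alpha$ to the two arcs into which it divides $v$ gives two meridians $c_1,c_2$ with
\[
i(\lambda,c_1)+i(\lambda,c_2)\le i(\lambda,v).
\]
Both terms on the left are positive, so each is smaller than $i(\lambda,v)$. One of $c_1,c_2$ separates the two copies of $v$ in $Q$. Replacing $v$ by this curve gives a cut system as in (a).

\textbf{Case 2. $\Gamma$ has no loop and no cut vertex.} We show by induction on $n\ge3$ that a sphere with $n$ holes whose graph is connected, with no loop and no cut vertex, can be cut into pairs of pants each containing all three seams. For $n=3$, the graph is a triangle and there is nothing to do.

Let $n\ge4$, and pick a vertex $u$. It has a neighbor $v$ such that $\Gamma\setminus\{u,v\}$ is connected. Indeed, if $\Gamma\setminus u$ has no cut vertex, any neighbor will do. Otherwise, take an end block of $\Gamma\setminus u$. Since $\Gamma$ has no cut vertex, $u$ is adjacent to a vertex $v$ of this block that is not a cut vertex of $\Gamma\setminus u$.

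Only one edge $e$ joins $u$ to $v$, since two nonparallel arcs between them would have other boundary circles on both sides. Let $p$ be the curve bounding a neighborhood of $u\cup e\cup v$. The pair of pants bounded by $u,v,p$ meets the lamination in arcs from $u$ to $v$, from $u$ to $p$ and from $v$ to $p$. All three kinds occur, because neither $u$ nor $v$ is a cut vertex. On the other side of $p$, the graph is $\Gamma/e$ with parallel edges identified. It is connected, with no loop and no cut vertex. All the arcs are essential, so making $p$ geodesic does not change these patterns. This completes the induction and proves (b).
\end{proof}

\begin{corollary}\label{cor:chain}
Let $\lambda$ be either an element of $\cO$ or a weighted multicurve that crosses every meridian. For every cut system $\Sigma_0$, there are cut systems $\Sigma_1,\ldots,\Sigma_r$, with $r\ge0$, such that consecutive ones are compatible,
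\[
i(\lambda,\Sigma_0)>i(\lambda,\Sigma_1)>\cdots>i(\lambda,\Sigma_r),
\]
and $\lambda\in U_P$ for some $P\supset\Sigma_r$. In particular, $\cO\subset\cT$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:surgery} repeatedly. The process stops if $i(\lambda,\Sigma)$ takes only finitely many values below any given bound. This is clear for a weighted multicurve. If $\lambda\in\cO$, then by compactness of $\Lambda$ there is $\kappa>0$ with $i(\lambda,\Sigma)\ge\kappa\,\ell(\Sigma)$ for all cut systems $\Sigma$, and only finitely many cut systems have length below a given bound.
\end{proof}

\section{Tight Paths: Staying Near an Ending Lamination}\label{sec:near}

The goal of this section is the following theorem. The case that matters is when $\Delta(\xi)$ meets the limit set.

\begin{theorem}\label{thm:near}
Let $\xi\in\EL$, and let $N\subset\PML$ be an open neighborhood of $\Delta(\xi)$. There is an open neighborhood $N'$ of $\Delta(\xi)$ such that $N'\cap\cO$ is contained in a single path component of $N\cap\cT$.
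\end{theorem}

\subsection{Highly twisted laminations}
For a pants decomposition $P$ by meridians and $\eps>0$, define
\[
H_P(\eps):=\{\lambda\in U_P\ |\ i(\lambda,p)<\eps\,\ell(\lambda)\,\ell(p)\text{ for some curve $p$ of $P$}\}.
\]
This set is open and scale-invariant.

\begin{lemma}\label{lem:H}
The set $H_P(\eps)$ is nonempty and path connected.
\end{lemma}

\begin{proof}
Use the Dehn--Thurston coordinates $(m,t)$ for $P$, where $m_p=i(\lambda,p)$ and $t_p$ is the twisting about $p$ \cite{PH}. All three seams occur in a pair of pants exactly when its three boundary weights satisfy the strict triangle inequalities. Hence
\[
U_P=K_P\times\R^{3g-3},
\]
where $K_P$ is an open convex cone of positive vectors containing $(1,\ldots,1)$.

We check that $\ell$ is convex in these coordinates. The points of $U_P$ with all $t_p\ge0$ are carried by one standard train track, with weights that are linear in $(m,t)$. The Dehn twist about $p$ acts by $t_p\mapsto t_p+m_p$. So any compact subset of $U_P$ is carried by the image of that track under a multitwist, again with weights linear in $(m,t)$. Finally, hyperbolic length is a convex function of the weights on a train track \cite[Theorem A.1]{Mirzakhani}.

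Fix $m\in K_P$. The fiber of $H_P(\eps)$ over $m$ is the complement in $\R^{3g-3}$ of
\[
\Big\{t\ \Big|\ \ell(m,t)\le\min_p\frac{m_p}{\eps\,\ell(p)}\Big\}.
\]
This set is convex, and it is compact because $\ell$ is proper. As $3g-3\ge2$, the fiber is nonempty and connected. An open subset of $K_P\times\R^{3g-3}$ with nonempty connected fibers is connected, and hence path connected.
\end{proof}

For a cut system $\Sigma$, let $H_\Sigma(\eps)$ be the union of the sets $H_P(\eps)$ over all pants decompositions $P\supset\Sigma$.

\begin{lemma}\label{lem:HSigma}
The set $H_\Sigma(\eps)$ is path connected. If $\Sigma$ and $\Sigma'$ are compatible, then $H_\Sigma(\eps)\cap H_{\Sigma'}(\eps)\ne\emptyset$.
\end{lemma}

\begin{proof}
The second statement holds because some pants decomposition contains $\Sigma\cup\Sigma'$.

For the first, note that $S\setminus\Sigma$ is planar. By Hatcher--Thurston \cite{HT}, any two pants decompositions containing $\Sigma$ are related by a sequence of moves that keep $\Sigma$. Each move replaces a curve $p$ by a curve $p'$ in the same four-holed sphere $X$, with $i(p,p')=2$. By Lemma~\ref{lem:H}, it is enough to show that $H_P(\eps)$ meets $H_{P'}(\eps)$ when $P$ and $P'$ differ by one such move.

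Draw in $X$ the six edges of a tetrahedron whose vertices are the boundary circles, in such a way that each of $p$ and $p'$ separates a pair of opposite edges. Take two parallel copies of each edge. In each pair of pants outside $X$, take three parallel copies of each seam. There are then six endpoints on either side of each curve common to $P$ and $P'$, so the arcs can be joined into a multicurve. In each pair of pants of $P$ or of $P'$, this multicurve consists of seams, and all three kinds occur. So it defines a point of $U_P\cap U_{P'}$.

Twisting about a curve of $\Sigma$ preserves $U_P\cap U_{P'}$ and the intersection numbers with that curve, while it makes the length tend to infinity. After enough twists we obtain a point of $H_P(\eps)\cap H_{P'}(\eps)$.
\end{proof}

\subsection{Surgery from a long cut system}
The idea is to start the surgeries of Corollary~\ref{cor:chain} from a cut system that is already more efficient than every short one. Then all cut systems that appear are long, and so they are close to $\xi$.

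\begin{proof}[Proof of Theorem~\ref{thm:near}]
If $\xi$ is tight, we may take $N'$ to be the component of the open set $N\cap\cT$ containing $\Delta(\xi)$. So assume that $\xi$ is not tight.

Fix a cut system $\Sigma_*$, and let $A$ be the maximum of $i(\cdot,\Sigma_*)$ on $\PML$.

\begin{claim}
There are $\eps>0$, $M>0$ and an open neighborhood $N_1\subset\PML$ of $\Delta(\xi)$ with the following property. If $\Sigma$ is a cut system with $\ell(\Sigma)>M$, and $i(\lambda,\Sigma)\le A$ for some $\lambda\in N_1$, then the image of $H_\Sigma(\eps)$ in $\PML$ is contained in $N$.
\end{claim}

Suppose the claim fails. Then there are cut systems $\Sigma_k$ with $\ell(\Sigma_k)\to\infty$, curves $p_k$ not crossing $\Sigma_k$, and points $\lambda_k,\lambda'_k\in\PML$, such that $\lambda_k$ converges to some $\mu\in\Delta(\xi)$, $\lambda_k'\notin N$, and
\[
i(\lambda_k,\Sigma_k)\le A,\qquad \frac{i(\lambda'_k,p_k)}{\ell(p_k)}\to0 .
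\]
Pass to a subsequence so that $\Sigma_k/\ell(\Sigma_k)\to\sigma$, $p_k/\ell(p_k)\to\pi$ and $\lambda_k'\to\lambda'\notin N$. Then
\[
i(\mu,\sigma)=i(\sigma,\pi)=i(\pi,\lambda')=0.
\]
Applying \ref{L2} three times gives $\lambda'\in\Delta(\xi)\subset N$, a contradiction. This proves the claim.

Increase $M$ so that $M\ge\ell(\Sigma_*)$ and $\eps M>A$. Let $\mathcal F$ be the finite set of cut systems of length at most $M$.

Let $\mu\in\Delta(\xi)$. It crosses every meridian and is not tight, so alternative (a) of Lemma~\ref{lem:surgery} holds for every cut system. Apply this to a member of $\mathcal F$ minimizing $i(\mu,\cdot)$. By continuity, we get a cut system $\Sigma_\mu$ and an open neighborhood $N_\mu\subset N_1$ of $\mu$ such that
\[
i(\lambda,\Sigma_\mu)<\min_{\Sigma\in\mathcal F}i(\lambda,\Sigma)\le A\qquad\text{for all }\lambda\in N_\mu. \tag{$\ast$}
\]

Now let $\lambda\in N_\mu\cap\cO$, and let $\Sigma_\mu=\Sigma_0,\Sigma_1,\ldots,\Sigma_r$ be given by Corollary~\ref{cor:chain}. The numbers $i(\lambda,\Sigma_j)$ decrease. So by $(\ast)$, each $\Sigma_j$ satisfies $\ell(\Sigma_j)>M$ and $i(\lambda,\Sigma_j)\le A$. By the claim and Lemma~\ref{lem:HSigma},
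\[
H_{\Sigma_0}(\eps)\cup\cdots\cup H_{\Sigma_r}(\eps)
\]
is a path connected subset of $N\cap\cT$. It contains $\lambda$. Indeed, $\lambda\in U_P$ for some $P\supset\Sigma_r$, and since $i(\lambda,\Sigma_r)\le A<\eps\,\ell(\Sigma_r)$, some curve $p$ of $\Sigma_r$ has $i(\lambda,p)<\eps\,\ell(p)$.

Therefore $N_\mu\cap\cO$ lies in the path component $Z_\mu$ of $N\cap\cT$ that contains $H_{\Sigma_\mu}(\eps)$. If $\mu'\in N_\mu\cap\Delta(\xi)$, then $N_\mu\cap N_{\mu'}$ meets the dense set $\cO$, so $Z_\mu=Z_{\mu'}$. As $\Delta(\xi)$ is connected, $Z_\mu$ does not depend on $\mu$. We take $N'=\bigcup_\mu N_\mu$.
\end{proof}

\section{Tight Paths: Forgetting the Closed Leaf}\label{sec:leaf}

Corollary~\ref{cor:gabai} only remembers the laminations $h(s)^*$. In this section, we arrange for these to be tight.

\begin{theorem}\label{thm:leaf}
Let $N\subset\PML$ be open, and let $\lambda_0,\lambda_1$ be filling laminations in the same path component of $N\cap\cT$. Then there is a PL almost filling path $h$ from $\lambda_0$ to $\lambda_1$, with projective image in $N$, such that $h(s)^*$ is tight for every $s$.
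\end{theorem}

The main step is the following proposition. For a curve $c$, let
\[
W_c:=\{\nu\in\ML(S\setminus c)\ |\ |\nu|\cup c\text{ is tight}\}.
\]
By \ref{L1} and Lemma~\ref{lem:tight}(i), this is an open subset of $\ML(S\setminus c)$.

\begin{proposition}\label{prop:dense}
The tight measured laminations form an open dense subset of $W_c$.
\end{proposition}

\begin{proof}
Only density needs proof. Let $W\subset W_c$ be open and nonempty. After shrinking $W$, we may assume that there is a single $P$ such that $|\nu|\cup c$ is $P$-tight for all $\nu\in W$. By Corollary~\ref{cor:chain}, it suffices to find a weighted multicurve $\nu\in W$ that crosses every meridian.

We will choose $\nu$ so that $|\nu|\cup c$ is a pants decomposition of $S$. By Lemma~\ref{lem:tight}(ii), none of its curves is a meridian. So a meridian that does not cross $\nu$ must be a nonperipheral curve in the component $X$ of $S\setminus|\nu|$ containing $c$. The surface $X$ is a one-holed torus or a four-holed sphere, and we must choose $\nu$ so that it contains no meridian. We use that, for each component $Y$ of $S\setminus c$, the mapping class group of $Y$ acts minimally on $\PML(Y)$ \cite{FLP}.

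\textbf{Case 1. $c$ is nonseparating.} Take a pants decomposition containing $c$ for which $X$ is a one-holed torus. By minimality, we can apply a mapping class of $S\setminus c$ and choose weights so that the curves other than $c$ form an element $\nu\in W$. A nonperipheral curve in $X$ is part of a basis of $\pi_1X$. If it were a meridian, the image of $\pi_1X$ in $\pi_1V$ would be cyclic. Then the commutator $\partial X\subset|\nu|$ would be a meridian, which it is not.

\smallskip
In the other cases, $c$ separates $S$ into $Y_1$ and $Y_2$. We may assume that $W=W_1\times W_2$, with $W_j$ open in $\ML(Y_j)$. Fix $\nu_2\in W_2$ supported on a pants decomposition of $Y_2$. Now $X$ is a four-holed sphere. We name its boundary circles $\gamma_1,\gamma_2\subset Y_1$ and $\gamma_3,\gamma_4\subset Y_2$. A nonperipheral curve in $X$ bounds a pair of pants together with $\gamma_1$ and one other circle $\gamma_j$. If this curve is a meridian, then $\gamma_1$ is conjugate to $\gamma_j^{\pm1}$ in $\pi_1V$, and Lemma~\ref{lem:tight}(ii) gives
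\[
i(\gamma_1,P)=i(\gamma_j,P). \tag{$\star$}
\]

\textbf{Case 2. $c$ is separating and $g\ge3$.} We may assume that $Y_1$ has genus at least $2$. Choose a curve $\delta\subset Y_1$ with a multiple in $W_1$. By Lemma~\ref{lem:tight}(ii), $i(\delta,P)>0$. There is a pants decomposition $R$ of $Y_1$ for which $\gamma_1$ and $\gamma_2$ are different curves. The inequality $i(\cdot,\gamma_1)>i(\cdot,\gamma_2)$ then defines a nonempty open subset of $\PML(Y_1)$. By minimality, we can move $R$ by a mapping class so that $i(\delta,\gamma_1)>i(\delta,\gamma_2)$.

Let $\tau$ be the Dehn twist about $\delta$. The multicurves $\tau^k(R)$ converge projectively to $\delta$, and for $j=1,2$,
\[
i(\tau^k\gamma_j,P)=k\,i(\delta,\gamma_j)\,i(\delta,P)+O(1).
\]
Replace $R$ by $\tau^k(R)$ for a large $k$. Then a multiple $\nu_1$ of $R$ lies in $W_1$, and $i(\gamma_1,P)>i(\gamma_j,P)$ for $j=2,3,4$. So $(\star)$ is impossible, and we take $\nu=\nu_1+\nu_2$.

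\textbf{Case 3. $c$ is separating and $g=2$.} Here $\gamma_1,\gamma_2$ are the two sides of a curve $\gamma\subset Y_1$, which we have to choose, and $\gamma_3,\gamma_4$ are the two sides of $\gamma'=|\nu_2|$. Since $c$ is not a meridian, the image $G$ of $\pi_1Y_1$ in $\pi_1V$ is nonabelian. It is therefore free of rank two, and $\pi_1Y_1\to G$ is an isomorphism. Let $n$ be the number of $G$-orbits of vertices in the minimal $G$-invariant subtree of a Cayley tree of $\pi_1V$.

We note that if a nonperipheral curve of $Y_1$ equals $x^a$ in $\pi_1V$, with $a\ge1$, then $a\le n$. Indeed, the curve is not a proper power in $G$, so $G\cap\langle x\rangle=\langle x^a\rangle$. If $z$ is a vertex on the axis of $x$, then $z,xz,\ldots,x^{a-1}z$ lie in the minimal subtree and belong to different $G$-orbits.

Let $y$ generate the maximal cyclic subgroup of $\pi_1V$ containing $\gamma'$. Identify $H_1(V)$ with $\Z^2$, and define $f:H_1(Y_1)\to\Z$ by $f(\cdot)=\det(\cdot,y)$. Consider curves of $Y_1$ converging projectively to an element of $W_1$ of irrational slope. Their intersection numbers with $P$ tend to infinity. So do their values of $|f|$, unless $f=0$. Thus we can choose $\gamma$, with a multiple $\nu_1\in W_1$, such that
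\[
i(\gamma,P)>i(\gamma',P),\qquad\text{and}\qquad f(\gamma)=0\ \text{ or }\ |f(\gamma)|>n.
\]
Let $\nu=\nu_1+\nu_2$, and suppose that $X$ contains a meridian. By $(\star)$, it bounds a pair of pants with $\gamma_1$ and $\gamma_2$. So its disk cuts $V$ into two solid tori, with $\gamma$ on the boundary of one and $\gamma'$ on the boundary of the other. Their cores form a basis of $\pi_1V$. Up to conjugacy and inversion, the second core is $y$, and $\gamma=x^a$ for the first core $x$ and some $a\ge1$. Hence $|f(\gamma)|=a$ lies between $1$ and $n$, contrary to the choice of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leaf}]
Cover a path from $\lambda_0$ to $\lambda_1$ by finitely many open subsets of $\ML$, each of which projects into $N$ and is a convex subset of some $U_P$ in its Dehn--Thurston coordinates. Filling laminations are dense, so we may assume that $\lambda_0$ and $\lambda_1$ lie in one such set $\Omega$. The path $h$ will consist of the two segments $[\lambda_0,\lambda]$ and $[\lambda,\lambda_1]$, for a suitable $\lambda\in\Omega$.

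For $\lambda$ outside a countable union of hyperplanes, this path is PL almost filling. For each curve $c$, let $E_c$ be the closure of
\[
\{\nu+tc\ |\ \nu\in W_c\text{ is not tight},\ t>0\}.
\]
By Proposition~\ref{prop:dense}, $E_c$ is nowhere dense in the polyhedron $B_c$. So $E_c\cap\Omega$ is a countable union of compact sets, each nowhere dense in a hyperplane. These sets do not contain the filling laminations $\lambda_0,\lambda_1$. For each of them, the set of $\lambda$ for which $[\lambda_0,\lambda]$ or $[\lambda,\lambda_1]$ meets it is nowhere dense in $\Omega$. By Baire's theorem, we can choose $\lambda$ so that $h$ is PL almost filling and misses every $E_c$.

If $h(s)$ has no closed leaf, then $h(s)^*=|h(s)|$ is $P$-tight. Otherwise, $h(s)=\nu+tc$ with $t>0$ and $h(s)^*=|\nu|$. Then $\nu\in W_c$, and $\nu$ is tight because $h(s)\notin E_c$.
\end{proof}

\section{Connectivity}\label{sec:proofs}

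\subsection{Ending laminations}
We first combine the previous two sections into a local statement for one handlebody.

\begin{theorem}\label{thm:local}
Let $\xi\in\EL$, and let $W$ be an open neighborhood of $\xi$ in $\EL$. There is an open neighborhood $W'\subset W$ of $\xi$ such that any two points of $W'\cap\EL_V$ are joined by a path in $W\cap\EL_V$.
\end{theorem}

\begin{proof}
For $\delta>0$, let $\cU_\delta$ be the set of laminations that contain a point of $PT(S)$ at distance less than $\delta$ from $\xi$. This set is open in the Hausdorff topology, and it is closed under passing to larger laminations.

We can fix $\delta$ so that $\cU_\delta\cap\EL\subset W$. Otherwise, there would be ending laminations $\eta_k\in\cU_{1/k}$ outside $W$. Every Hausdorff limit of $\eta_k$ contains a leaf of $\xi$, and hence all of $\xi$. Then $\eta_k\to\xi$ by \ref{L3}, a contradiction.

Next, there is an open neighborhood $N\subset\PML$ of $\Delta(\xi)$ such that every sublamination of $|\lambda|$ lies in $\cU_\delta$ whenever $\lambda\in N$. To see this, suppose that $\lambda_k$ converges to a point of $\Delta(\xi)$ and that $L_k$ is a sublamination of $|\lambda_k|$. By \ref{L1} and \ref{L2}, every Hausdorff limit of $L_k$ contains $\xi$, so $L_k\in\cU_\delta$ for large $k$.

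Let $N'$ be given by Theorem~\ref{thm:near}, and put
\[
W':=\{\eta\in W\ |\ \Delta(\eta)\subset N'\}.
\]
This is an open neighborhood of $\xi$, since the map in \ref{L3} is closed. Let $\eta_0,\eta_1\in W'\cap\EL_V$, and choose $\lambda_j\in\Delta(\eta_j)\subset N'\cap\cO$. Then $\lambda_0$ and $\lambda_1$ lie in the same path component of $N\cap\cT$. Theorem~\ref{thm:leaf} gives a PL almost filling path $h$ between them such that each $h(s)^*$ is tight and lies in $\cU_\delta$.

Apply Corollary~\ref{cor:gabai} with $\cU$ the set of tight laminations in $\cU_\delta$. We get a path from $\eta_0$ to $\eta_1$ in $\EL\cap\cU$. It lies in $W$ by the choice of $\delta$, and in $\EL_V$ by Lemma~\ref{lem:tight}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
First suppose that $\mathcal V=\{V\}$. To each $\xi\in W$, assign the path component of $W\cap\EL_V$ that contains all points of $\EL_V$ sufficiently close to $\xi$. By Theorem~\ref{thm:local} and the density of $\EL_V$, this assignment is well defined and locally constant. Since $W$ is connected, it is constant. So $W\cap\EL_V$ is path connected.

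Now let $\mathcal V$ be arbitrary. The set $\EL_V$ is determined by any cut system of $V$, so we may assume that $\mathcal V$ is countable. By \ref{L4}, $W$ is completely metrizable, and density follows from Baire's theorem.

Let $\eta_0,\eta_1\in W\cap\bigcap_V\EL_V$. The space $\mathcal P$ of paths in $W$ from $\eta_0$ to $\eta_1$, with the uniform topology, is nonempty and completely metrizable by \ref{L4}. For $V\in\mathcal V$, the paths lying in $\EL_V$ form an open subset $\mathcal P_V\subset\mathcal P$. We check that it is dense. Given a path in $\mathcal P$, subdivide it so that its $j$-th piece lies in a small connected open set $W_j\subset W$. Move each interior subdivision point to a point of $W_j\cap W_{j+1}\cap\EL_V$. By the first paragraph, consecutive points can then be joined inside $W_j\cap\EL_V$, and the resulting path is close to the given one. By Baire's theorem, $\bigcap_V\mathcal P_V$ is nonempty.
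\end{proof}

\subsection{Masur domains}
We recall Otal's definition \cite{Otal,KS} for a compression body $C$ with exterior boundary $S$. Let $\mathcal M'\subset\PML$ be the closure of the set of weighted multicurves consisting of meridians of $C$. If $C$ has more than one meridian, then $\cO(C)$ is the set of laminations having positive intersection with every element of $\mathcal M'$. If $C$ has only one meridian $m$, then $\cO(C)$ is the set of laminations having positive intersection with every nonzero element of $B_m$. In both cases, a filling lamination that has positive intersection with every limit of meridians of $C$ belongs to $\cO(C)$. In the first case, this follows from \ref{L2} by passing to one component of each multicurve. This property is all that we need.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Gluing handlebodies to the interior boundary components of $C_j$ gives a handlebody $V_j$ with boundary $S$, and every meridian of $C_j$ is a meridian of $V_j$. Let $\Phi$ be the set of filling laminations in $\cO(V_1)\cap\cdots\cap\cO(V_k)$. Then
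\[
\Phi\subset\cO(C_1)\cap\cdots\cap\cO(C_k),
\]
and $\Phi$ is dense in $\PML$. It is the full preimage of $\EL_{V_1}\cap\cdots\cap\EL_{V_k}$, which is connected by Theorem~\ref{thm:B} and \ref{L4}. The map in \ref{L3} is closed and has connected fibers, so $\Phi$ is connected. Any subset of $\PML$ that contains a dense connected set is connected.
\end{proof}

\subsection{The curve graph}
By Masur--Minsky, the curve graph $\cC=\cC(S)$ is hyperbolic and pseudo-Anosov maps act on it loxodromically \cite{MM99}, and the set $\cD=\cD(V)$ of meridians is quasiconvex \cite{MM04}. We have $\partial\cC=\EL$, and a sequence of curves converges to $\xi\in\partial\cC$ if and only if all of its accumulation points in $\PML$ lie in $\Delta(\xi)$ \cite{Klarreich,Hamenstadt}. Hence $\EL_V$ is the set of points of $\partial\cC$ that are not limits of points of $\cD$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
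Let $\cC_r$ be the complement of the $r$-neighborhood of $\cD$. Each $\xi\in\EL_V$ has a neighborhood in $\cC\cup\partial\cC$ whose intersection with $\cC$ lies in $\cC_r$. By hyperbolicity, geodesics between points sufficiently close to $\xi$ stay in this neighborhood. So all curves sufficiently close to $\xi$ lie in one component of $\cC_r$. This component is a locally constant function of $\xi$. By Theorem~\ref{thm:B}, it is the same component $Z$ for all $\xi\in\EL_V$.

It remains to show that $x\in Z$ whenever $d(x,\cD)$ is large. Below, $O(1)$ denotes a bound that depends only on $S$. The mapping class group acts coboundedly on $\cC$ and contains a loxodromic element, so $x$ lies on a bi-infinite edge path that is a quasi-geodesic with uniform constants. Fix $y\in\cD$. One of the two rays $\rho$ of this path starting at $x$ has Gromov products $(y\,|\,\rho(t))_x=O(1)$ for all $t$.

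By quasiconvexity, $(y\,|\,z)_x\ge d(x,\cD)-O(1)$ for all $z\in\cD$. If $d(x,\cD)$ is large, hyperbolicity then gives $(z\,|\,\rho(t))_x=O(1)$ for all $z\in\cD$ and all $t$. Hence the endpoint of $\rho$ lies in $\EL_V$, and
\[
d(\rho(t),\cD)\ge d(x,\cD)+d(x,\rho(t))-O(1).
\]
For $R$ sufficiently large in terms of $r$ and $d(x,\cD)\ge R$, the ray $\rho$ lies in $\cC_r$. It eventually enters $Z$, so $x\in Z$.
\end{proof}

\end{document}
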